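# Trailing vortex solutions of the stationary Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady viscous flow in a half-space when the incoming uniform stream carries a vortex. No smallness or symmetry is assumed. First, we construct a solution for every circulation and every smooth inflow profile with the appropriate decay. Second, we prove that every solution whose energy grows slowly enough converges downstream to the Oseen vortex. Third, we establish the axial velocity deficit of order $z^{-1}\log z$ predicted by Batchelor in 1964. Its coefficient is Batchelor's if the defect of total head is integrable over the inlet, and exactly half of his if the inflow is a potential swirl outside a compact set.

## 1. Introduction

### 1.1. Trailing vortices

Consider a fluid streaming through the half-space $\mathbb R^3_+=\{(x,z):x\in\mathbb R^2,\ z>0\}$. We choose units in which the viscosity and the speed of the stream equal $1$, and write the velocity as $e_3+u$. Steady motions then solve

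$$\boxed{\partial_zu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{z=0}=a.}\tag{NS}$$

We are interested in inflow data with circulation, that is, $a\sim\alpha x^\perp/(2\pi|x|^2)$ for large $|x|$. This is the usual idealization of the flow behind a wing tip. The parameter $\alpha\in\mathbb R$ is the circulation Reynolds number, which is large in applications.

The Oseen vortex has vorticity and velocity

$$G_t(x)=\frac1{4\pi t}e^{-|x|^2/4t},\qquad \Theta_t(x)=\frac{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4t}\big).$$

Batchelor [2] predicted that the horizontal and axial components of $u$ behave far downstream like

$$u_h\sim\alpha\Theta_z,\qquad u_3\sim-\frac{\alpha^2}{8\pi}(\log z)\,G_z.\tag{1.1}$$

The slowing of the core is caused by the rise of the pressure on the axis as the swirl decays. The derivation of (1.1), like the later theory of Moore and Saffman [14], is formal: it assumes axial symmetry and uses a boundary layer approximation. We know of no earlier proof that (NS) has solutions with this behavior.

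### 1.2. Criticality

The far wake is described by the rescaled fields $\sqrt S\,u(\sqrt S\,x,St)$. As $S\to\infty$, they formally solve the $2d$ Navier–Stokes equations with time $t$, and the axial velocity becomes a passive scalar.

The circulation is invariant under this scaling. Hence the nonlinearity never becomes negligible, however far downstream one looks. Moreover, the Dirichlet integral of a trailing vortex diverges logarithmically. For large $\alpha$ we therefore face a critical problem with large data and no global energy bound.

### 1.3. The $2d$ theory

Gallay and Wayne [9] proved that the Oseen vortex is the only planar flow emanating from a point vortex, whatever the circulation; see also [7]. By a rescaling argument of Carpio [4], this uniqueness implies convergence for large times. These proofs rely on the $L^1$ bound for the scalar vorticity, which has no analogue for (NS).

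That bound is also lost in exterior planar domains. There, Iftimie, Karch and Lacave [11] and Gallay and Maekawa [8] obtained convergence for small circulation. The second work rests on an estimate that allows the energy of the perturbation to grow logarithmically.

### 1.4. The stationary $3d$ theory

Leray [13] constructed steady flows past a body for data of any size. Finn [5] and Babenko [1] determined their wakes, which are governed to leading order by the linear Oseen system; see [6]. These flows have finite Dirichlet integral and carry no net circulation downstream.

Closest to our setting is the work of Wittwer [17], who treated $z$ as a time variable in a half-space and obtained the downstream asymptotics of small, localized flows. Large swirling flows in a half-space were recently constructed by Wang, Xie and Zhang [18], in the different setting of forced, self-similar solutions without a stream.

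### 1.5. A sketch of the results

**Theorem 1.1 (Simplified statement).** *Let $\alpha,\gamma\in\mathbb R$. Let $a$ be any smooth vector field on $\mathbb R^2$ such that, outside a compact set,*

$$a_h=\frac{\alpha x^\perp}{2\pi|x|^2},\qquad a_3=-\frac{\gamma}{|x|^2}.$$

*Then (NS) has a smooth solution satisfying, uniformly in $x$ as $z\to\infty$,*

$$u_h=\alpha\Theta_z+o(z^{-1/2}),\qquad u_3=-\Big(\frac{\alpha^2}{16\pi}+\pi\gamma\Big)(\log z)\,G_z+o\Big(\frac{\log z}z\Big).$$

Taking $\gamma=\alpha^2/(16\pi^2)$ gives flows that obey (1.1) for every circulation. The most obvious choice, $\gamma=0$, gives half of Batchelor's coefficient. Inside the compact set the inflow is arbitrary, and may include backflow.

### Notations and conventions

We write $\|\cdot\|_p$ for the $L^p(\mathbb R^2)$ norm at fixed $z$, in physical or Fourier variables, and $\|\cdot\|=\|\cdot\|_2$. A *slab* is a set $\mathbb R^2\times(0,S)$. We regard $\Theta_t$ as a horizontal vector in $\mathbb R^3$. Our tensor conventions are $(f\otimes g)_{ij}=f_ig_j$, $(\nabla f)_{ij}=\partial_if_j$ and $(\operatorname{div}g)_j=\partial_ig_{ij}$.

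The Fourier transform $\hat f(k)=\int fe^{-ik\cdot x}dx$ is always taken in $x$. We set $\kappa=|k|$ and $\ell=k/\kappa$. A subscript $\ell$ or $\ell^\perp$ denotes contraction with that vector.

Implicit constants may depend on $a$ and, from Section 5 on, on the solution. We will often use the relations $\partial_t\Theta_t=\Delta\Theta_t$, $\Theta_t\cdot\nabla G_t=0$, $|\hat\Theta_t|=\kappa^{-1}e^{-t\kappa^2}$, and the bounds

$$\|\hat\Theta_t\|_1+\|\Theta_t\|_4^2+\|\nabla\Theta_t\|\lesssim t^{-1/2},\qquad \|\partial_t\Theta_t\|\lesssim t^{-1},\qquad \|\Theta_t-\Theta_{Kt}\|^2\lesssim\log K\quad(K\ge1).$$

## 2. Statement of results and outline of the proof

### 2.1. The class of solutions

Throughout, we assume that

$$a=\alpha\Theta_1+v_0,\qquad v_0\in L^{4/3}(\mathbb R^2)\cap\bigcap_m H^m(\mathbb R^2),\tag{2.1}$$

and we write

$$b(x,z)=\alpha\Theta_{1+z}(x),\qquad v=u-b.$$

**Definition 2.1.** A weak solution of (NS) is *admissible* if

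$$\int_0^S\big(\|\nabla v\|^2+S^{-1}\|v\|^2\big)\,dz\lesssim S^{1/10}\qquad\text{for }S\ge1.\tag{2.2}$$

We will see in Section 5.1 that admissible solutions are smooth and that their pressure can be chosen square integrable on slabs. We always make this choice.

### 2.2. The main theorems

**Theorem 2.2.** *Let $\alpha\in\mathbb R$, and let $a$ satisfy (2.1).*

*(i) (Existence) There is an admissible solution of (NS).*

*(ii) (Convergence) Every admissible solution satisfies*

$$\lim_{z\to\infty}\big(\|v(z)\|+\sqrt z\,\|\hat v(z)\|_1\big)=0,\qquad \int_0^S\|\nabla u\|^2dz=\Big(\frac{\alpha^2}{8\pi}+o(1)\Big)\log S.$$

In particular $\|v(z)\|_\infty=o(z^{-1/2})$. To describe the axial flow, let $B=p+u_3+\frac12|u|^2$ be the difference between the total head and its value in the undisturbed stream.

**Theorem 2.3.** *Let $u$ be an admissible solution. Then*

$$\sup_x\big|u_3(x,z)+\beta(\log z)G_z(x)\big|=o\Big(\frac{\log z}{z}\Big)\qquad\text{as }z\to\infty$$

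*in each of the following cases.*

*(i) (Integrable head defect) $B(\cdot,0)\in L^1(\mathbb R^2)$ and $\beta=\alpha^2/(8\pi)$.*

*(ii) (Prescribed velocity) $v_0+\gamma(1+|x|^2)^{-1}e_3\in L^1(\mathbb R^2)$ and $\beta=\alpha^2/(16\pi)+\pi\gamma$.*

Case (i) corresponds to Batchelor's setting, in which the total head outside the core has its upstream value. Theorem 1.1 follows from Theorem 2.2 and case (ii).

**Remark 2.4.** We do not claim uniqueness, and we do not compute the terms of order $1/z$. The proof of Theorem 2.2(ii) does not use the hypothesis $v_0\in L^{4/3}$.

### 2.3. Outline of the proof

In Section 3 we solve the linear problem explicitly, one horizontal frequency at a time. We use $z$ as an evolution variable, as in [17]. We also use a technique of Bedrossian, Germain and Harrop-Griffiths [3]: a perturbed Oseen column is estimated frequency by frequency in a Wiener algebra, as a perturbation of decoupled planar problems for the horizontal and axial components. Their Fourier transform is along the axis, whereas ours is across it.

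In Section 4 we prove existence. We combine Hopf's extension [10] with a weighted energy estimate in the spirit of Ladyzhenskaya and Solonnikov [12].

The main difficulty is to improve (2.2) to a scale-invariant bound, which we do in Section 5. We compare $u$ with a much wider vortex, a device used in [8]. This shows that where the energy attains a record value $N$, the dissipation is $o(\sqrt N)$. Fourier splitting [15] shows that the dissipation is at least $c\sqrt N$, so $N$ must stay bounded.

In Section 6 we show that every limit of the rescaled flows is the Oseen vortex, and upgrade this to uniform convergence. In Section 7 we compute the axial flow. The two planar uniqueness statements that we need are proved in Appendix A.

## 3. The linear problem

### 3.1. Statement of the estimates

We consider

$$\partial_zv-\Delta v+\mu v+\nabla q+\operatorname{div}g=0,\qquad\nabla\cdot v=0,\qquad v|_{z=0}=v_0,\tag{3.1}$$

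with $\mu\in[0,1]$. The case $\mu>0$ is needed only in Section 4, and in that case we assume $v_0=0$.

Define $\lambda\ge0$ and $\Lambda=1+\lambda$ by $\lambda\Lambda=\kappa^2+\mu$. Then $\kappa\le\Lambda\approx1+\kappa$. If $\mu=0$, then also $\lambda\le\min(\kappa,\kappa^2)$. For $\sigma>0$ set

$$J_\sigma^+f(z)=\int_0^ze^{-\sigma(z-z')}f\,dz',\qquad J_\sigma^-f(z)=\int_z^\infty e^{-\sigma(z'-z)}f\,dz',\qquad E_\sigma f(z)=\sigma\int_0^\infty e^{-\sigma|z-z'|/4}f\,dz',$$

and abbreviate $\tilde f=J_\Lambda^-f$. With $\phi=|\hat g|$, define

$$c(k)=\Lambda|\hat v_0|+E_\kappa\phi(0)+E_\Lambda\phi(0),\qquad \mathcal A(k,z)=\Lambda^{-1}(E_\lambda\phi+E_\kappa\phi+E_\Lambda\phi).$$

**Proposition 3.1.** *Let $v$ be a weak solution of (3.1) whose $H^1$ norm on slabs is finite and grows at most polynomially. Assume that $\int_0^\infty(1+z)^{-3/4}\|g\|^2dz<\infty$. Then the pressure can be chosen so that*

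$$|\hat q|\lesssim\phi+E_\kappa\phi+e^{-\kappa z}c.\tag{3.2}$$

*If $\mu=0$, then moreover*

$$|\hat v|\lesssim e^{-\lambda z}c+\mathcal A+\frac\kappa\Lambda J_\lambda^+\big(|\hat g_{\ell\ell^\perp}|+|\hat g_{\ell3}|\big),\tag{3.3}$$

$$|\ell\cdot\hat v_h|\lesssim\kappa|\hat v_3|+\mathcal A+e^{-\kappa z}c,\tag{3.4}$$

$$\Big|\hat v_3-e^{-\lambda z}m+\frac{i\kappa}{\lambda+\Lambda}J_\lambda^+\hat g_{\ell3}\Big|\lesssim\mathcal A+e^{-\kappa z}c+\frac\kappa\Lambda e^{-\lambda z}c,\tag{3.5}$$

*where $m=\hat v_{0,3}+\tilde r(0)$ and $r=\hat q+\hat g_{33}$.*

We record three elementary facts about the right-hand sides.

First, $E_\sigma\phi$ is dominated by the Hardy–Littlewood maximal function of $\phi$ in $z$. The weights $(1+|z|/L)^{-3/4}$ belong to the Muckenhoupt class $A_2$ uniformly in $L>0$. Hence, for $\sigma\in\{\lambda,\kappa,\Lambda\}$,

$$\int_0^\infty(1+z/L)^{-3/4}\|E_\sigma\phi\|^2dz\lesssim\int_0^\infty(1+z/L)^{-3/4}\|g\|^2dz.\tag{3.6}$$

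Second, $\|c/\Lambda\|\lesssim\|v_0\|+\int_0^\infty(1+z)^{-1}\|g\|\,dz<\infty$. Consequently

$$\|e^{-\lambda z}c\|+\sqrt z\,\|e^{-\lambda z}c\|_1\to0\qquad\text{as }z\to\infty.\tag{3.7}$$

Since $v_0\in H^{1/2}$, we also have $\Lambda^{-1/2}c\in L^2$. Thus (3.2) and (3.6) show that $q$ is square integrable on slabs.

Third, if $\mu=0$ and $\tau=|z-z'|$, the kernels of the maps $\phi\mapsto\mathcal A$ and $\frac\kappa\Lambda J^+_\lambda$ are bounded, respectively, by

$$C(1+\tau)^{-1}e^{-\lambda\tau/8}\qquad\text{and}\qquad C(1+\tau)^{-1/2}e^{-\lambda\tau/2}.\tag{3.8}$$

### 3.2. Proof of Proposition 3.1

We will use the following consequence of Young's inequality. Take a composition of at most four operators of the form $\sigma J_\sigma^\pm$, and let $\sigma_0$ be the smallest of the rates. Then its kernel is $O(\sigma_0e^{-\sigma_0|z-z'|/2})$, so the composition is dominated by $E_{\sigma_0}$.

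We define $\hat q$ by the $\ell$-component of the transformed equation. The other components then hold by the weak formulation. For almost every $k$ we obtain a system of ordinary differential equations in $z$, with all unknowns of polynomial growth. In particular $\sigma-\partial_z$ is inverted by $J_\sigma^-$.

*The pressure.* Set $j=i\kappa(\hat g_{\ell3}+\hat g_{3\ell})$. The divergence of (3.1) reads

$$(\partial_z^2-\kappa^2)r=\kappa^2(\hat g_{\ell\ell}-\hat g_{33})-\partial_zj.$$

Factoring out $\kappa-\partial_z$ gives

$$(\partial_z+\kappa)r=\kappa n-j,\qquad n:=J_\kappa^-\big(j-\kappa(\hat g_{\ell\ell}-\hat g_{33})\big).\tag{3.9}$$

The operator $\partial_z-\Delta+\mu$ becomes $(\Lambda-\partial_z)(\partial_z+\lambda)$. The axial equation is therefore

$$(\partial_z+\lambda)\hat v_3=-J_\Lambda^-(i\kappa\hat g_{\ell3}+\partial_zr).$$

We insert (3.9) and use $\partial_z\hat v_3=-i\kappa\,\ell\cdot\hat v_h$ to obtain

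$$\tilde r=\tilde n-iJ_\Lambda^-\hat g_{3\ell}-i\ell\cdot\hat v_h+\frac\lambda\kappa\hat v_3.\tag{3.10}$$

At $z=0$ this yields $\Lambda|\tilde r(0)|\lesssim c$. Applying $J_\Lambda^-$ to (3.9) gives

$$\tilde r=e^{-\kappa z}\tilde r(0)+J_\kappa^+(\kappa\tilde n-\tilde\jmath\,),\qquad r=(\Lambda+\kappa)\tilde r-\kappa\tilde n+\tilde\jmath.\tag{3.11}$$

Since $|j|\lesssim\kappa\phi$ and $|n|\lesssim\kappa J^-_\kappa\phi$, we find $\Lambda|\tilde r|+|r|\lesssim E_\kappa\phi+e^{-\kappa z}c$. This proves (3.2).

*The velocity.* Let $\mu=0$. Both $f=\hat v_3$ and $f=\ell^\perp\cdot\hat v_h$ satisfy an equation of the form

$$(\Lambda-\partial_z)(\partial_z+\lambda)f=-i\kappa f_1-\partial_zf_2,$$

with $(f_1,f_2)=(\hat g_{\ell3},r)$ and $(f_1,f_2)=(\hat g_{\ell\ell^\perp},\hat g_{3\ell^\perp})$ respectively. Its solution is

$$f=e^{-\lambda z}\big(f(0)+\tilde f_2(0)\big)-\tilde f_2+\lambda J_\lambda^+\tilde f_2-\frac{i\kappa}{\lambda+\Lambda}\big(J_\lambda^+f_1+\tilde f_1-e^{-\lambda z}\tilde f_1(0)\big).$$

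The identity $\kappa-\lambda=\lambda/(\kappa+\lambda)$ gives $\lambda J_\lambda^+e^{-\kappa z}\le2\kappa e^{-\lambda z}$. Together with (3.11) and the composition bound, this proves (3.5). It also proves (3.3) for these two components. Finally, (3.10) gives (3.4), and (3.3) for the component $\ell\cdot\hat v_h$. ∎

## 4. Construction of solutions

In this section we prove Theorem 2.2(i). For a large parameter $L$, let

$$\vartheta(z)=(1+z/L)^{-1/10},\qquad X(w)=\int_0^\infty\big(\vartheta\|\nabla w\|^2+|\vartheta'|\,\|w\|^2\big)\,dz.$$

### 4.1. Extension of the data

**Lemma 4.1.** *Let $\varepsilon\in(0,1)$ and $L\ge\varepsilon^{-2}$. There are a divergence-free field $H$ with $H|_{z=0}=a$ and a tensor $g_0$ with the following properties.*

*(i) $\partial_zH-\Delta H+H\cdot\nabla H=\operatorname{div}g_0$, and $\int\vartheta\|g_0\|^2dz=o(L^{1/2})$ as $L\to\infty$ for fixed $\varepsilon$.*

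*(ii) $\int\vartheta\|H\otimes w\|^2dz\lesssim\varepsilon^2X(w)$ whenever $w|_{z=0}=0$, uniformly in $\varepsilon$ and $L$.*

*(iii) $\sup_z\|H-b\|<\infty$, and $\int_0^S\|\nabla(H-b)\|^2dz=O(\log S)$ as $S\to\infty$.*

*Proof.* Let $K=\varepsilon^{-2}$, $s=K(L+z)$ and $\rho_s=e^{s\Delta_x}a_3$. We carry the low frequencies of the data by

$$H^\flat=\alpha\Theta_s+(-K\nabla_x\rho_s,\ \rho_s).$$

This field is divergence-free, and $\partial_zH^\flat=K\Delta_xH^\flat$. Since $K\le\sqrt s$ and $a_3\in L^{4/3}$,

$$\|H^\flat\|_\infty+\|H^\flat\|_4^2+\|\nabla H^\flat\|\lesssim s^{-1/2}.$$

The remaining data are $a-H^\flat|_{z=0}=(a^\sharp,\operatorname{div}_xA)$, where $A=-\int_0^{KL}\nabla_x\rho_t\,dt$. Both $a^\sharp$ and $A$ are bounded in $W^{1,\infty}$, uniformly in $\varepsilon$ and $L$. For fixed $\varepsilon$ we have $\|a^\sharp\|_{H^2}^2=O(\log L)$. Also $\|\nabla_x\rho_t\|_{H^2}=o(t^{-3/4})$ as $t\to\infty$, by density of test functions in $L^{4/3}$. Therefore $\|A\|_{H^2}=o(L^{1/4})$.

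Let $\zeta(z)$ be Hopf's cutoff. It is smooth, takes values in $[0,1]$, equals $1$ near $0$, vanishes for $z\ge\varepsilon$, and satisfies $|\zeta'|\le\varepsilon/z$. Set

$$H^\sharp=\big((z\zeta)'a^\sharp-\zeta'A,\ \ \zeta\operatorname{div}_xA-z\zeta\operatorname{div}_xa^\sharp\big),\qquad H=H^\flat+H^\sharp.$$

Then $H$ is divergence-free and has trace $a$, and $|H^\sharp|\lesssim\varepsilon/z$. For fixed $\varepsilon$, the field $H^\sharp$ is bounded uniformly in $L$, and $\|H^\sharp\|_{H^1(\mathbb R^3_+)}=o(L^{1/4})$.

Property (i) now holds with $g_0=H\otimes H-\nabla H+e_3\otimes H^\sharp+K\nabla_xH^\flat$. For (ii), we apply Hardy's inequality on $0<z<1$ to $H^\sharp$, and use $\vartheta\|H^\flat\|_\infty^2\lesssim\varepsilon^2|\vartheta'|$. Property (iii) is immediate. ∎

### 4.2. The fixed point argument

We look for $u=H+w$. Let $\mathcal V$ be the space of divergence-free fields in $H^1_0(\mathbb R^3_+)$. Fix $R\ge1$. Given $\bar w\in\mathcal V$, the Lax–Milgram lemma provides a unique $w\in\mathcal V$ solving

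$$\partial_zw-\Delta w+R^{-1}w+\nabla q+\operatorname{div}(\bar w\otimes w+g^\flat)=0,\qquad g^\flat=\mathbf 1_{z<R}(g_0+H\otimes\bar w+\bar w\otimes H).\tag{4.1}$$

**Lemma 4.2.** *For $L$ larger than an absolute constant, and uniformly in $R$ and $\varepsilon$,*

$$X(w)\lesssim\int\vartheta\|g_0\|^2dz+\varepsilon^2X(\bar w)+L^{-1/2}X(\bar w)X(w).$$

*Proof.* On a slab of thickness $S$, Sobolev's inequality gives

$$\|f\|_{L^4}^4\lesssim\|f\|_{L^2}\big(\|\nabla f\|_{L^2}+S^{-1}\|f\|_{L^2}\big)^3.\tag{4.2}$$

For $S=2^nL$ this yields $\int_0^S\|\bar w\otimes w\|^2dz\lesssim2^{7n/10}L^{1/2}X(\bar w)X(w)$. Since $7/10<3/4$, summing over $n\ge0$ gives

$$\int(1+z/L)^{-3/4}\|\bar w\otimes w\|^2dz\lesssim L^{1/2}X(\bar w)X(w).\tag{4.3}$$

Next we apply (3.2) with $g=\bar w\otimes w+g^\flat$ and zero boundary data. We have $e^{-\kappa z}E_\kappa\phi(0)\le E_\kappa\phi(z)$, and $E_\Lambda\phi\lesssim E_\kappa\phi$ for $\kappa\ge1$. Therefore

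$$|\hat q|\lesssim\phi+E_\kappa\phi+\mathbf 1_{\kappa\le1}e^{-\kappa z}\int_0^\infty e^{-z'/4}\phi\,dz'.$$

We estimate this in $L^2(|\vartheta'|\,dz\,dk)$. The first two terms are controlled by (3.6) and (4.3), since $|\vartheta'|\le L^{-1}(1+z/L)^{-3/4}$.

In the last term, $g^\flat$ contributes at most $C\int\vartheta\|g^\flat\|^2dz$, because $\int|\vartheta'|\,dz=1$. For $\bar w\otimes w$ we use

$$|\widehat{\bar w\otimes w}|\le\|\bar w\|\|w\|,\qquad\|w(z)\|^2\le z(1+z)^{1/10}X(w),\qquad\int_{\kappa\le1}\int_0^\infty e^{-2\kappa z}dz\,dk<\infty,$$

and obtain a contribution $CL^{-1}X(\bar w)X(w)$. Altogether,

$$\int|\vartheta'|\big(\|q\|^2+\|\bar w\otimes w\|^2\big)dz\lesssim\int\vartheta\|g^\flat\|^2dz+L^{-1/2}X(\bar w)X(w).\tag{4.4}$$

We may now test (4.1) with $\vartheta w$. This gives

$$\tfrac12X(w)\le\int_{\mathbb R^3_+}\vartheta|g^\flat||\nabla w|+\int_{\mathbb R^3_+}|\vartheta'||w|\big(|\partial_zw|+|q|+|\bar w||w|+|g^\flat|\big).$$

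As $|\vartheta'|\le\vartheta/L$, the term containing $\partial_zw$ is at most $L^{-1/2}X(w)$ and can be absorbed. The lemma follows from the Cauchy–Schwarz inequality, (4.4) and Lemma 4.1(ii). ∎

*Proof of Theorem 2.2(i).* Choose first $\eta$ and $\varepsilon$ small, and then $L$ large. By Lemmas 4.1(i) and 4.2, the map $\bar w\mapsto w$ preserves the condition $X\le\eta L^{1/2}$. Under this condition, the unweighted energy estimate gives $\|w\|_{H^1}\le C_R$.

These two bounds define a convex, weakly compact subset of $\mathcal V$ that is mapped into itself. The map is weakly continuous on this set, by local compactness and uniqueness for (4.1). The Schauder–Tychonoff theorem therefore gives a fixed point $w_R$.

The bound on $X(w_R)$ is independent of $R$. A subsequence thus converges as $R\to\infty$, weakly in $H^1$ on slabs and strongly in $L^2_{\rm loc}$, to a field $w$ with $X(w)<\infty$. Then $u=H+w$ solves (NS), and it is admissible by Lemma 4.1(iii). ∎

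## 5. The scale-invariant energy bound

### 5.1. Preliminary estimates

From now on $u$ is an arbitrary admissible solution. The pair $(v,p)$ solves (3.1) with $\mu=0$ and

$$g=b\otimes b+v\otimes v+g',\qquad g'=b\otimes v+v\otimes b-e_3\otimes\partial_zb.$$

Here

$$\|b\otimes b\|\lesssim(1+z)^{-1/2},\qquad\|g'\|\lesssim(1+z)^{-1/2}\|v\|+(1+z)^{-1}.$$

Since $b\cdot\nabla b$ is a horizontal gradient, *$b\otimes b$ does not contribute to the last term of (3.3).*

By (2.2) and (4.2), we have $\int_0^S(\|v\|_4^4+\|g\|^2)\,dz\lesssim S^{7/10}$. Hence Proposition 3.1 applies, and (3.6) and (3.7) give

$$\lim_{S\to\infty}S^{-1}\int_0^S\big(\|v\|_4^4+\|g\|^2+\|p\|^2+\|\mathcal A\|^2\big)\,dz=0.\tag{5.1}$$

We apply the standard interior and boundary estimates for the Stokes system [6, Chapter IV] on unit cubes and sum over the cubes. It follows that $v$ and $p$ belong to every $H^m$ on slabs, with norms that grow at most polynomially in the thickness.

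Define

$$e(S)=\frac1S\int_S^{2S}\|v\|^2dz,\qquad d(S)=\int_S^{2S}\|\nabla v\|^2dz,\qquad N(S)=1+\sup_{1\le s\le S}e(s).$$

The goal of this section is the following.

**Proposition 5.1.** *The functions $e$ and $d$ are bounded on $[1,\infty)$. Moreover, there is a constant $C$ such that, for every $\eta\in(0,1)$,*

$$\limsup_{S\to\infty}\frac1{\eta S}\int_S^{(1+\eta)S}\|v\|^2dz\le C.\tag{5.2}$$

### 5.2. Low frequencies

**Lemma 5.2.** *For $M>0$ and $N\ge N(S)$,*

$$\frac1S\int_S^{2S}\|e^{-MS\kappa^2}\hat v\|^2dz\lesssim\frac{N^2}{M^2}+\frac NM+o(1),\tag{5.3}$$

$$e(S)\lesssim Md(S)+\frac{N^2}{M^2}+\frac NM+o(1).\tag{5.4}$$

*Here $o(1)\to0$ as $S\to\infty$, uniformly in $M$ and $N$.*

*Proof.* By (3.7) and (5.1), the first two terms of (3.3) contribute $o(1)$. For $z\le2S$, the last term multiplied by $e^{-MS\kappa^2}$ has $L^2$ norm at most a constant times

$$\|\kappa e^{-MS\kappa^2}\|\int_0^{2S}\|v\|^2dz'+\|\kappa e^{-MS\kappa^2}\|_\infty\int_0^{2S}\|g'\|\,dz'\lesssim\frac{SN}{MS}+\frac{\sqrt{SN}}{\sqrt{MS}}.$$

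This proves (5.3). Since $(1-e^{-MS\kappa^2})^2\le MS\kappa^2$, (5.4) follows. ∎

### 5.3. Comparison with a wider vortex

For $K\ge1$ let $b_K=\alpha\Theta_{K(1+z)}$ and $v_K=u-b_K$. Let $e_K$ and $d_K$ be the quantities $e$ and $d$ computed for $v_K$. Then

$$|\sqrt{e_K}-\sqrt e|\lesssim\sqrt{\log K},\qquad|\sqrt{d_K}-\sqrt d|\lesssim1.\tag{5.5}$$

**Lemma 5.3.** *Let $\psi$ be Lipschitz and supported in $[\frac14,2]$, with $0\le\psi\le1$. Put $\Psi(z)=\psi(z/S)$. If $N\ge N(S)$ and $1\le K\le N$, then*

$$\int\big(-\Psi'\|v_K\|^2+\Psi\|\nabla v_K\|^2\big)\,dz\le C\frac NK+o(1)\sqrt N.$$

*The constant $C$ is independent of $\psi$. For fixed $\psi$, $o(1)\to0$ as $S\to\infty$, uniformly in $K$ and $N$.*

*Proof.* With $F_K=u\otimes b_K-e_3\otimes\partial_zb_K$, we have

$$\partial_zv_K-\Delta v_K+u\cdot\nabla v_K+\nabla p+\operatorname{div}F_K+(K-1)\Delta_xb_K=0.$$

Testing with $\Psi v_K$ and integrating over $\mathbb R^3_+$ gives

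$$\int\big(-\tfrac12\Psi'|v_K|^2+\Psi|\nabla v_K|^2\big)=\int\Psi F_K:\nabla v_K-(K-1)\int\Psi\Delta_xb_K\cdot v_K+\mathcal R,\tag{5.6}$$

where

$$|\mathcal R|\le\int|\Psi'||v_K|\big(|v||v_K|+|p|+|F_K|+|\partial_zv_K|\big).$$

On $S/4\le z\le2S$, the mean of $\|v_K\|^2$ is $O(N)$ by (5.5). The mean squared $L^2$ norm of the bracket in $\mathcal R$ tends to zero by (2.2) and (5.1), because $|v_K|\le|v|+CS^{-1/2}$. Thus $\mathcal R=o(1)\sqrt N$.

Next, $\|F_K\|\lesssim(Kz)^{-1/2}\|v\|+z^{-1/2}$. The first term on the right of (5.6) is therefore at most $\frac12\int\Psi|\nabla v_K|^2+CN/K$.

Finally, $|K\widehat{\Delta_xb_K}|\lesssim K\kappa e^{-KS\kappa^2/4}$ on the support of $\Psi$. Hence the second term is bounded by

$$CS^{-1}\int_{S/4}^{2S}\|e^{-KS\kappa^2/8}\hat v_K\|\,dz.$$

Since $|\hat b-\hat b_K|\lesssim KS\kappa$, replacing $v_K$ by $v$ changes this expression by $O(1)$. By (5.3) at the scales $S/4$, $S/2$ and $S$, it is then $O(N/K)$. ∎

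We will use two piecewise linear weights. The function $\psi_1$ rises from $0$ to $1$ on $[\frac12,1]$ and falls to $0$ on $[1,2]$. The function $\psi_2$ rises on $[\frac14,\frac12]$, equals $1$ on $[\frac12,1]$, and falls on $[1,2]$. For these weights, the left side in Lemma 5.3 is bounded below, respectively, by

$$e_K(S)-e_K(S/2)\qquad\text{and}\qquad e_K(S)-e_K(S/4)+d_K(S/2).\tag{5.7}$$

### 5.4. Proof of Proposition 5.1

Suppose that $e$ is unbounded. For large $T$, let $K=N=N(T)$, and let $S$ be a point where $e_K$ attains its maximum on $[1,T]$. By (5.5), $e(S)\ge N/2$. In particular $S\to\infty$ as $T\to\infty$.

Lemma 5.3, (5.7) and the maximality of $S$ give

$$e_K(S/2)\ge e_K(S)-o(\sqrt N),\qquad d_K(S/2)=o(\sqrt N).$$

By (5.5), it follows that $e(S/2)\ge N/3$ and $d(S/2)=o(\sqrt N)$. Now apply (5.4) at the scale $S/2$ with $M=D\sqrt N$, where $D$ is fixed. We obtain

$$N\lesssim D^{-2}N+o(N),$$

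which is false if $D$ is large enough. Hence $e$ is bounded.

We can now take $K=1$ and $N=\sup_SN(S)$ in Lemma 5.3. The weight $\psi_2$ shows that $d$ is bounded. Modifying $\psi_2$ so that it falls to zero on $[1,1+\eta]$ gives (5.2). ∎

## 6. Convergence to the Oseen vortex

In this section we prove Theorem 2.2(ii). For a field $f$, write $f_S(x,t)=\sqrt S\,f(\sqrt S\,x,St)$. This scaling preserves the $L^2$ norm on cross-sections.

### 6.1. The rescaled flows

**Lemma 6.1.** *As $S\to\infty$, $v_S\to0$ in $L^2_{\rm loc}(\mathbb R^2\times(0,\infty))$.*

*Proof.* By Proposition 5.1, for every $T>0$ and all large $S$,

$$T^{-1}\int_0^T\|v_S\|^2dt+\int_T^{2T}\|\nabla_xv_S\|^2dt\lesssim1.\tag{6.1}$$

The momentum equation can be written as

$$\partial_zZ=\Delta_xv-\operatorname{div}_x(u_h\otimes u)-(\nabla_xp,0),\qquad Z=v+u_3u+pe_3-\partial_zu.$$

Let $Q$ act as the planar Leray projection on the horizontal components, and as the identity on the third component. Then

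$$\partial_tQZ_S=\Delta_xQv_S-Q\operatorname{div}_x\big((u_S)_h\otimes u_S\big).\tag{6.2}$$

By (2.2) and (5.1), $Z_S-v_S\to0$ in $L^2(0,T;L^2)$. By (3.4), (3.7) and (5.1), $Qv_S-v_S\to0$ in $L^2(T,2T;L^2)$.

On compact time intervals in $(0,\infty)$, the field $QZ_S$ is bounded in $L^2_tL^2_x$, and the right side of (6.2) is bounded in $L^1_tH^{-3}_x$. By the Aubin–Lions–Simon lemma [16], $QZ_S$ is precompact in $L^2_tH^{-1}_{\rm loc}$, and hence so is $v_S$. Interpolating with (6.1), we find that a subsequence of $v_S$ converges in $L^2_{\rm loc}$ to a field $V$.

The limit satisfies (6.1) and $\operatorname{div}_xV_h=0$. By (5.2), it belongs to $L^\infty(0,\infty;L^2)$.

We now pass to the limit in (6.2) against test fields in $C_c^\infty(\mathbb R^2\times[0,\infty))$ whose horizontal part is divergence-free. The quadratic term is equi-integrable near $t=0$, because

$$\int_0^T\int_{|x|<R}|u_S|^2\,dx\,dt\lesssim T\log(2+R^2/T).$$

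The boundary term disappears, because $Z(\cdot,0)\in L^2$ and its dilations converge weakly to zero.

Therefore $U=\alpha\Theta_t+V_h$ solves the $2d$ Navier–Stokes equations, $V_3$ solves $\partial_tV_3+U\cdot\nabla V_3=\Delta V_3$, and $V(t)\rightharpoonup0$ as $t\to0$. Lemma A.2 gives $V_h=0$, and then Lemma A.1 gives $V_3=0$. ∎

**Lemma 6.2.** *As $S\to\infty$, $e(S)+d(S)\to0$.*

*Proof.* Consider (5.6) with $K=1$. By Lemma 6.1 and the decay of $\Theta$ at infinity, $v\otimes b\to0$ in $L^2(\mathbb R^2\times(S/4,2S))$. The same is true of $\partial_zb$. Since $\nabla_xv_S\rightharpoonup0$, we also have $\int\Psi\,b\otimes b:\nabla v\to0$. Hence the right side of (5.6) tends to zero, and the weights $\psi_1,\psi_2$ give

$$e(S)\le e(S/2)+o(1),\qquad e(S)+d(S/2)\le e(S/4)+o(1).$$

Choose a sequence along which $e(S)\to\bar e:=\limsup e$. Along this sequence, $e(S/2)\to\bar e$ and $d(S/2)\to0$. By (5.4), $\bar e\lesssim M^{-2}+M^{-1}$ for every $M$. Thus $\bar e=0$, and it follows that $d\to0$. ∎

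Since $\|\nabla_xb\|^2=\alpha^2/(8\pi(1+z))$, Lemma 6.2 already gives the asymptotics of the Dirichlet integral.

### 6.2. Uniform convergence

For a function $Y\ge0$, write $Y^*(z)=\sup_{[z/2,2z]}Y$.

**Lemma 6.3.** *Let $Y$ be locally bounded, with at most polynomial growth. Suppose that for each $\delta>0$ there is $z_\delta$ such that $Y\le\delta(1+Y^*)$ on $[z_\delta,\infty)$. Then $Y(z)\to0$ as $z\to\infty$.*

*Proof.* If $z\ge z_\delta$ and $Y(z)\ge2\delta$, there is $z'\in[z/2,2z]$ with $Y(z')\ge Y(z)/(3\delta)$. We iterate this step. For small $\delta$, polynomial growth forces the iteration to enter $[z_\delta/2,z_\delta]$. This takes at least $\log_2(z/z_\delta)$ steps, so

$$Y(z)\le(3\delta)^{\log_2(z/z_\delta)}\sup_{[z_\delta/2,z_\delta]}Y.$$

Hence $\limsup Y\le2\delta$. ∎

*The $L^2$ estimate.* Let $Y(z)=\|v(z)\|$ and $g''=v\otimes v+g'$. Ladyzhenskaya's inequality $\|v\|_4^2\lesssim\|v\|\|\nabla_xv\|$ and Lemma 6.2 give

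$$\Big(\int_{z/2}^{2z}\|g''\|^2dz'\Big)^{1/2}\le o(1)(1+Y^*(z)).$$

We now use (3.3). Both of its kernels are bounded in $L^2(dz')$ uniformly in $k$. Hence the part of $g''$ in $[z/2,2z]$ contributes $o(1)(1+Y^*)$.

By (3.8), the remaining part of $\mathcal A$ is $O(z^{-1/2}\log z+z^{-3/20})$ in $L^2$. The remaining part of the last term of (3.3) is bounded in $L^2$ by a constant times

$$z^{-1}\int_0^z\|v\|^2dz'+z^{-1/2}\int_0^z\|g'\|\,dz'=o(1).$$

Together with (3.7), this shows that $Y\le o(1)(1+Y^*)$. By Lemma 6.3, $\|v(z)\|\to0$. In particular,

$$\int_0^S\|g\|\,dz\lesssim\sqrt S.\tag{6.3}$$

*The Wiener algebra estimate.* Now let $Y(z)=\sqrt z\,\|\hat v(z)\|_1$. Fix $\delta\in(0,1)$, and set $M=(1+Y^*(z))/\delta$ and $\rho=M/\sqrt z$. The frequencies $\kappa\le\rho$ contribute at most $CM\|v(z)\|$ to $Y$.

For $\kappa\ge\rho$, both kernels in (3.8) are bounded by $C(1+\tau)^{-1/2}e^{-\lambda(\rho)\tau/8}$. The integral of this function in $\tau$ is $O(1/\rho)$. On $[z/2,2z]$ we have $\|\hat g\|_1\lesssim(1+Y^*)^2/z$. This interval therefore contributes at most $C(1+Y^*)^2/M$ to $Y$.

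Outside this interval $\tau\ge z/2$. For large $z$, the kernels restricted to $\kappa\ge\rho$ then have $L^2(dk)$ norm at most $C\tau^{-1}e^{-\tau/(C\delta^2z)}$. By the Cauchy–Schwarz inequality in $k$ and (6.3), the contribution to $Y$ is $O(\delta)$.

Using (3.7) once more, we conclude that

$$Y\lesssim\big(\delta+\delta^{-1}\|v(z)\|\big)(1+Y^*)+o(1).$$

Lemma 6.3 gives $Y\to0$. This completes the proof of Theorem 2.2. ∎

## 7. The axial flow

In this section we prove Theorem 2.3. Note that $u_3=v_3$. We measure scalar functions by

$$|f|_z=(1+z)^{1/2}\|\hat f(z)\|+(1+z)\|\hat f(z)\|_1,$$

and we call $f$, or its Fourier transform, *negligible* if $|f|_z=o(\log z)$. It suffices to show that

$$y=v_3+\beta\log(2+z)\,G_{1+z}$$

is negligible.

### 7.1. The effective inflow datum

We say that a function of $k$ has *size* $F(\rho)$ if its $L^2$ norm on the annulus $\rho\le\kappa\le2\rho$ is $O(\rho F(\rho))$ for small $\rho$.

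**Lemma 7.1.** *The function $c$ has size $\rho^{-1/2}$. In both cases of Theorem 2.3, the function $m+2\beta\log(1/\kappa)$ has size $\sqrt{\log(1/\rho)}$.*

*Proof.* We first show that $\hat g''(\cdot,z)$ has size $\sqrt{\log(1/\rho)}$, uniformly in $z$. The transforms of $v\otimes v$ and $\partial_zb$ are bounded. For $b\otimes v$, we split $\hat b$ at the frequency $\rho$. The low part has $L^1$ norm $O(\rho)$, and the high part has $L^2$ norm $O(\sqrt{\log(1/\rho)})$. The claim follows from Young's inequality.

Next, with $\xi=\kappa\sqrt{1+z}$, direct computation gives

$$|\widehat{b\otimes b}|\lesssim\log(2+1/\xi)\,e^{-\xi^2/4},\qquad(\widehat{b\otimes b})_{\ell\ell}=\frac{\alpha^2}{4\pi}\log\frac1\xi+O(1)\quad\text{for }\xi\le1.\tag{7.1}$$

For the second formula, write $b\cdot\nabla b=-\nabla_xP$. Then $(\widehat{b\otimes b})_{\ell\ell}=-\hat P$, and $P=-\alpha^2/(8\pi^2|x|^2)$ at infinity, up to a Gaussian error.

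Since $\hat v_0\in L^4$, these bounds prove the assertion about $c$.

*Case (i).* By (3.11), $r(0)-\tilde r(0)=O(\kappa c)$ for $\kappa\le1$. Thus, up to a term of size $1$, $m$ is the Fourier transform of

$$a_3+p(\cdot,0)+a_3^2=B(\cdot,0)-\tfrac12|a|^2+a_3^2.$$

As $\Theta_1\in L^4$ and $v_0\in L^{4/3}\cap L^2$, this function differs from $-\frac12\alpha^2|\Theta_1|^2$ by an integrable one. Its transform is therefore $-\frac{\alpha^2}{4\pi}\log\frac1\kappa+O(1)$.

*Case (ii).* Here $\hat v_{0,h}$ is bounded, and $\hat v_{0,3}=-2\pi\gamma\log\frac1\kappa+O(1)$. By (3.9) and (3.10), up to a term of size $\sqrt{\log(1/\rho)}$,

$$\tilde r(0)=-\big(J_\Lambda^-\,\kappa J_\kappa^-(\widehat{b\otimes b})_{\ell\ell}\big)(0).$$

The right side is minus an integral in $z$ against a positive kernel. This kernel has mass $1/\Lambda=1+O(\kappa^2)$ and is bounded by $C\kappa e^{-\kappa z/2}$. By (7.1),

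$$(\widehat{b\otimes b})_{\ell\ell}=\frac{\alpha^2}{8\pi}\log\frac1\kappa+O\big(1+|\log(\kappa(1+z))|\big),$$

and the error has bounded integral against the kernel. Hence $m=-\big(2\pi\gamma+\frac{\alpha^2}{8\pi}\big)\log\frac1\kappa$, up to a term of the stated size. ∎

**Remark 7.2.** The last computation explains the factor one half. If the inlet velocity is prescribed, the inlet pressure at frequency $\kappa$ is an average of the pressure of the vortex over distances $z\approx1/\kappa$. At those distances the core has radius $\kappa^{-1/2}$ rather than $1$, and this halves the logarithm.

### 7.2. Reduction to a Volterra equation

For a horizontal vector field $F$, define $\mathcal TF$ by

$$\widehat{\mathcal TF}=-\frac{ik}{\lambda+\Lambda}\cdot J_\lambda^+\hat F.$$

Suppose that $(1+z)^{1/2}\|\hat U\|_1+(1+z)^{1/4}\|U\|_4\le\eta(z)$. We claim that, for $z\ge2$,

$$|\mathcal T(Uf)|_z\lesssim\int_0^1t^{-3/4}(1-t)^{-1/2}\,\eta(zt)\,|f|_{zt}\,dt.\tag{7.2}$$

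Indeed, the kernel of $\mathcal T$ is $O(\tau^{-1/2}e^{-\lambda\tau/2})$. For $z'\ge z/2$, we use $\|\widehat{Uf}\|_p\lesssim\|\hat U\|_1\|\hat f\|_p$ with $p=1,2$. For $z'\le z/2$, we use $\|\widehat{Uf}\|_4\lesssim\|U\|_4\|f\|$. In that range the kernel has $L^4(dk)$ norm $O(z^{-3/4})$ and $L^{4/3}(dk)$ norm $O(z^{-5/4})$. This proves (7.2).

**Lemma 7.3.** *The function $y-\mathcal T(u_hy)$ is negligible.*

*Proof.* We use (3.5), in which $\hat g_{\ell3}=\ell\cdot\widehat{u_hv_3}$. Summing the bounds of Lemma 7.1 over dyadic annuli shows that the following three functions are negligible:

$$e^{-\lambda z}m+\beta\log(2+z)\,e^{-\kappa^2(1+z)},\qquad e^{-\kappa z}c,\qquad\frac\kappa\Lambda e^{-\lambda z}c.$$

Frequencies bounded away from zero contribute exponentially small terms, since $|m|\lesssim c$ and $c/\Lambda\in L^2$.

We turn to $\mathcal A$. Theorem 2.2(ii) gives $\|\hat g''\|=o(z^{-1/2})$ and $\|\hat g''\|_1=o(z^{-1})$. By the first bound in (3.8), the contribution of $g''$ is negligible. For $b\otimes b$ we use (7.1) and split the integral at $z'=z/2$. Its contribution is at most

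$$C\log\big(2+(\kappa\sqrt z)^{-1}\big)e^{-\lambda z/16},$$

which is bounded in the norm $|\cdot|_z$.

It follows that $y-\mathcal T(u_hv_3)$ is negligible. It remains to replace $v_3$ by $y$. We have $\mathcal T(b\log(2+z)G_{1+z})=0$, because $\operatorname{div}_x(bG_{1+z})=0$. Finally, $\mathcal T(v_h\log(2+z)G_{1+z})$ is negligible by (7.2) and Theorem 2.2(ii). ∎

### 7.3. Proof of Theorem 2.3

Let $Y(z)=|y|_z/\log(2+z)$, and suppose that $Y$ does not tend to zero. Then there are $z_n\to\infty$ such that $Y(z_n)\gtrsim1$ and $\sup_{z\le z_n}Y\lesssim Y(z_n)$. Set

$$W_n(x,t)=\frac{z_n\,y(\sqrt{z_n}\,x,z_nt)}{Y(z_n)\log(2+z_n)},\qquad0<t\le1.$$

Then

$$t^{1/2}\|\hat W_n(t)\|+t\|\hat W_n(t)\|_1\lesssim1,\qquad\|\hat W_n(1)\|+\|\hat W_n(1)\|_1\to1.$$

Passing to a subsequence, we may assume that $W_n\rightharpoonup W$ in $L^2_{\rm loc}((0,1];L^2)$.

We rescale Lemma 7.3. By (7.2) and Theorem 2.2(ii), we may replace the rescaled $u_h$ by $\alpha\Theta_s$. For each $t\in(0,1]$ we obtain

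$$\hat W_n(t)=-\alpha\int_0^t\frac{e^{-z_n\lambda_n(t-s)}}{1+2\lambda_n}\,ik\cdot\widehat{\Theta_sW_n(s)}\,ds+o(1)\quad\text{in }L^1\cap L^2,$$

where $\lambda_n=\lambda(k/\sqrt{z_n})$. Note that $z_n\lambda_n\to\kappa^2$ locally uniformly, and that $z_n\lambda_n\gtrsim\min(\kappa,\kappa^2)$.

We claim that the integral converges strongly in $L^1\cap L^2$. By the proof of (7.2), the parts with $s$ near $0$ or near $t$ are uniformly small. On the remaining time interval, large frequencies contribute a uniformly small amount. Since $\Theta_s$ vanishes at infinity, it can also be replaced by a compactly supported field at a uniformly small cost. What is left converges pointwise and boundedly on a compact set of frequencies, by the weak convergence of $W_n$. This proves the claim.

Consequently

$$W(t)=-\alpha\int_0^t\operatorname{div}e^{(t-s)\Delta}\big(\Theta_sW(s)\big)\,ds,\qquad\|W(t)\|\lesssim t^{-1/2},\qquad W(1)\ne0.$$

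This contradicts Lemma A.1. Hence $y$ is negligible, and Theorem 2.3 follows. ∎

## Appendix A. Two-dimensional uniqueness results

In this appendix all fields are defined on $\mathbb R^2$, and $t$ denotes time.

**Lemma A.1.** *Suppose that, for $0<t\le T$, we have $\|W(t)\|\lesssim t^{-1/2}$ and*

$$W(t)=-\alpha\int_0^t\operatorname{div}e^{(t-s)\Delta}\big(\Theta_sW(s)\big)\,ds.$$

*Then $W=0$.*

*Proof.* We use $\|\Theta_s\|_4\lesssim s^{-1/4}$ twice in the integral equation. This gives first $\|W(t)\|_{4/3}\lesssim t^{-1/4}$, and then $\|W(t)\|_1\lesssim1$.

Let $\chi=\min(|x|,1)$. We have $\chi(x)\le\chi(x')+|x-x'|$, $\chi|\Theta_s|\lesssim1$ and $|\Theta_s|\lesssim s^{-1/2}$. Therefore

$$\|\chi W(t)\|_1\lesssim\int_0^t\big((t-s)^{-1/2}+s^{-1/2}\big)\,ds\lesssim\sqrt t.$$

For $t>0$, the function $W$ is smooth and solves $\partial_tW+\alpha\Theta_t\cdot\nabla W=\Delta W$. The operator $\Theta_t\cdot\nabla$ is $\partial_\theta$ multiplied by a real radial function. Hence the angular modes $W_n(|x|,t)e^{in\theta}$ of $W$ decouple, and the integral equation gives $W_0=0$.

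For $n\ne0$, Kato's inequality gives

$$(\partial_t-\Delta+|x|^{-2})|W_n|\le0.$$

Since $(-\Delta+|x|^{-2})\chi\ge0$, the integral $\int\chi|W_n|\,dx$ is nonincreasing in time. It tends to zero as $t\to0$, so $W_n=0$. ∎

The second lemma rests on the following theorem of Gallay and Wayne [9], in the form stated in [7, Theorem 1.1].

*Let $\omega\in C((0,T);L^1\cap L^\infty)$ be a mild solution of the planar vorticity equation. If $\omega(t)$ is bounded in $L^1$ and $\omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $\omega(t)=\alpha G_t$.*

**Lemma A.2.** *Let $U=\alpha\Theta_t+V$ be a weak solution of the $2d$ Navier–Stokes equations for $t>0$. Assume that*

$$V\in L^\infty(0,\infty;L^2),\qquad\sup_{T>0}\int_T^{2T}\|\nabla V\|^2dt<\infty,\qquad V(t)\rightharpoonup0\ \text{ as }t\to0.$$

*Then $V=0$.*

*Proof.* Away from $t=0$, the field $V$ lies in the energy class, so $U$ is smooth. Its vorticity $\omega$ has nonincreasing $L^2$ norm. It follows that $\|\omega(t)\|\lesssim t^{-1/2}$ and $\|U(t)\|_4\lesssim t^{-1/4}$. In particular $U$ is given by the Biot–Savart law.

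Letting the initial time tend to zero in Duhamel's formula gives

$$\omega(t)=\alpha G_t-\int_0^t\operatorname{div}e^{(t-s)\Delta}(U\omega)(s)\,ds.$$

As in Lemma A.1, we deduce first that $\|\omega(t)\|_{4/3}\lesssim t^{-1/4}$, and then that $\|\omega(t)\|_1\lesssim1$. The same formula gives continuity in $L^1\cap L^\infty$ for $t>0$.

Finally, $\omega(t)\to\alpha\delta_0$ in the sense of distributions, and hence weakly as measures. The theorem quoted above yields $\omega=\alpha G_t$, so $V=0$. ∎
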